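\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\artanh}{artanh}

\title{Reduced qKZ equation: the Lorentz mirror model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the planar Lorentz mirror model on its integrable line, which contains the standard model with mirror density $8/9$. We prove that a light ray reaches distance $n$ with probability at least $(\pi^2/2+o(1))/\log n$. The previous lower bound was $1/(2n+1)$. On a cylinder of circumference $L$ we establish the two logarithmic laws predicted for the Goldstone phase of crossing loops. For odd $L$ the infinite trajectory has density asymptotic to $\pi^2/(2\log L)$. For even $L$ the stiffness of the isotropic model is asymptotic to $(\log L)/2\pi$. Both laws come from exact solutions of discrete reduced quantum Knizhnik--Zamolodchikov equations.
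\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we solve two discrete reduced qKZ equations for the Lorentz mirror model and deduce that its trajectories obey logarithmic laws. In this model \cite{RC} each vertex of $\mathbb Z^2$ independently carries a two-sided diagonal mirror of one orientation with probability $a$, of the other orientation with probability $b$, or no mirror with probability $c$. Light travels along the edges. We take
\begin{equation}\label{weights}
a=\frac{2(1-u)}{d(u)},\qquad b=\frac{2u}{d(u)},\qquad c=\frac{u(1-u)}{d(u)},\qquad d(u)=(1+u)(2-u)
\end{equation}
with fixed $0<u<1$. The value $u=1/2$ gives the standard model with mirror density $8/9$.

Let $\theta_n$ be the probability that the ray leaving the origin upwards exits the square $[-n,n]^2$. On the cylinder $(\mathbb Z/L\mathbb Z)\times\mathbb Z$ with $L$ odd there is exactly one infinite trajectory. Let $\sigma_L$ be the probability that it contains a given vertical edge. For $L$ even all trajectories are closed. Let $S_L$ be the mean sum of their squared winding numbers per row. The quantity $LS_L$ measures the response to a twist of the boundary condition and is called the stiffness. We compute $\sigma_L$ and $S_L$ for every $L$ and prove that
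\begin{equation}\label{main}
\sigma_L\sim\frac{\pi^2}{2\log L},\qquad
LS_L\sim\frac{\sin\pi u}{2\pi}\,\log L,\qquad
\liminf_{n\to\infty}\theta_n\log n\ge\frac{\pi^2}{2}.
\end{equation}

At mirror density $1$ the trajectories are hulls of critical bond percolation, so that $\theta_n$ is bounded by a negative power of $n$, see \cite{G}. Simulations \cite{ZKC,OP} indicated that empty vertices destroy this behaviour and produce logarithms. The integrable line \eqref{weights} was studied in \cite{MNR}, and the logarithms were attributed in \cite{JRS} to the Goldstone phase of a sigma model. The renormalization group analysis of \cite{NSSO} predicts that $\theta_n$ has order $1/\log n$ and that the stiffness grows as $(\log L)/2\pi$. As far as we know, no such law has been proved at any density. The best rigorous lower bound in the plane is $\theta_n\ge1/(2n+1)$, due to Kozma and Sidoravicius \cite{KS}. For upper bounds on the localization length on cylinders see \cite{Li,Ry}. Relations \eqref{main} show that on the integrable line the escape exponent is zero, and they give a lower bound of the predicted order. We do not prove the matching upper bound in the plane.

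The main tool is taken from the paper of Kl\"umper, Nirov and Razumov \cite{KNR}, see also \cite{AK}. There a line that is cut to define a density operator receives its own spectral parameter. When this parameter equals that of a crossing line, the initial condition, unitarity and crossing relate the density operator to the one with the cut line reversed. This holds only at finitely many points, and it is noted in \cite{KNR} that this restriction causes problems for a lattice of finite width. We show that for the mirror model the discrete equations supply exactly the conditions that are missing in a polynomial interpolation.

Interpolation in the inhomogeneities was developed for this model by Di Francesco and Zinn-Justin \cite{DZ}, following observations in \cite{dGN}. It was applied to a current of non-crossing loops in \cite{dGNP}. From \cite{DZ,KZ} we quote one theorem, stated in section \ref{ss:poly}. The passage from odd cylinders to the plane is the argument of \cite{KS}.

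Section \ref{s:obj} introduces the $R$-operator and the transfer operators. In section \ref{s:do} we express the two observables through the stationary state. The reduced qKZ equations are derived and solved in section \ref{s:qkz}, and section \ref{s:hom} treats the homogeneous limit. The necessary estimates for orthogonal polynomials are proved in the appendix.

\section{Brauer diagrams and integrability objects}\label{s:obj}

\subsection{Preliminaries on diagrams}

A diagram is a pairing of a finite set of end points by strands. We work with linear combinations of diagrams. They are multiplied by gluing, with the right factor acting first, and each closed loop is replaced by $1$.

A diagram may also carry one or two marks. A mark is an arrow on a strand. It can slide along the strand, and reversing it changes the sign of the diagram. A closed loop with one mark is replaced by $0$. A closed loop with two marks is replaced by $1$ if the arrows agree and by $-1$ otherwise.

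\subsection{$R$-operator}

Consider two lines, each with an input and an output. Let $P$ join the input of each line to the output of the other. Let $E$ join the two inputs and the two outputs. With the coefficients \eqref{weights}, now regarded as rational functions, put
\[
R(u)=c\,1+a\,P+b\,E,\qquad \check R(u)=P R(u).
\]
If one line runs eastwards and the other upwards, then $1$ is an empty vertex, while $P$ and $E$ are the two mirrors. This is the $\mathrm O(N)$ solution \cite{ZZ} of the Yang--Baxter equation
\begin{equation}\label{ybe}
R_{12}(u)R_{13}(u+v)R_{23}(v)=R_{23}(v)R_{13}(u+v)R_{12}(u)
\end{equation}
at loop weight $N=1$, see \cite{MNR,DZ}.

\subsection{Unitarity and crossing relations}

Let the superscript $t$ exchange the input and the output of one line. Using $d(1-u)=d(u)$, $P^2=1$ and $PE=EP=E^2=E$, one checks that
\begin{equation}\label{uci}
R(u)R(-u)=1,\qquad R(u)^t=R(1-u),\qquad R(0)=P,\qquad R(1)=E.
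\end{equation}
Thus the reversal of a line, that is, the passage to the dual representation, shifts its spectral parameter by $1$.

\subsection{Monodromy and transfer operators}

Give the columns the parameters $z=(z_1,\dots,z_L)$, and give a row, labelled $0$, the parameter $w$. Define
\[
M_0(w|z)=R_{0L}(w-z_L)\cdots R_{01}(w-z_1),\qquad T=\tr_0M_0,\qquad T^\bullet=\tr_0^\bullet M_0.
\]
Here $\tr_0$ closes the row by an edge from column $L$ to column $1$, called the seam edge. The operation $\tr^\bullet_0$ also puts an eastward mark on this edge.

Let $s_i$ exchange $z_i$ and $z_{i+1}$, where $1\le i<L$. Equation \eqref{ybe} gives
\begin{equation}\label{exch}
\check R_{i,i+1}(z_i-z_{i+1})\,M_0(w|z)=M_0(w|s_iz)\,\check R_{i,i+1}(z_i-z_{i+1}).
\end{equation}
Write $z'=(z_1,\dots,z_{L-2})$, and let $C$ create an arc joining the sites $L-1$ and $L$. By crossing, $R_{0,L-1}(u)C=R_{0L}(1-u)C$. Unitarity then gives
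\begin{equation}\label{cup}
M_0(w|z',y-1,y)\,C=C\,M_0(w|z').
\end{equation}
Relations \eqref{exch} and \eqref{cup} pass to $T$ and $T^\bullet$.

\section{Density operator}\label{s:do}

\subsection{Stationary states}

We call real parameters physical if $0<w-z_i<1$ for all $i$. They define a mirror model on the cylinder with the weights \eqref{weights} at $u=w-z_i$ in column $i$. An identity of rational functions that holds for physical parameters holds identically.

A link pattern is a pairing of the $L$ sites, to which we add a point $-\infty$ if $L$ is odd. For physical parameters $T$ is a Markov operator on link patterns. The row with $P$ in column $i$, $E$ in column $i+1$ and no other mirrors is the diagram $E_{i,i+1}$. Hence $\lfloor L/2\rfloor$ consecutive rows form the diagram $E_{12}E_{34}\cdots$ with positive probability. We call such a group of rows a barrier.

A barrier sends all link patterns to the same one. Therefore, the fixed vectors of $T$ form a line, spanned by a vector $\psi$ with coefficient sum $1$. This vector is the law of the pattern induced by a lower half-cylinder. Almost surely there are infinitely many barriers in both directions, and their spacings have exponential tails. For even $L$ no strand passes a barrier, so all trajectories are closed. For odd $L$ exactly one strand passes, so there is exactly one infinite trajectory $\Gamma$.

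The upper half-cylinder gives in the same way the unique $\psi^*$ with $\psi^*T=\psi^*$ and coefficient sum $1$. The reflection in a horizontal line exchanges $a$ and $b$, and so acts on the parameters as
\begin{equation}\label{refl}
(w,z)\mapsto(1-w,-z).
\end{equation}

\subsection{Pfaffians}\label{ss:pf}

Put
\[
K(x)=\frac{x}{1-x^2},\qquad K_{ij}=K(z_i-z_j),\qquad\text{so that}\qquad K(x)K(x-1)=-\frac1{d(x)}.
\]
For even $N$ define
\[
Z_N(z_1,\dots,z_N)=\Pf(K_{ij})\prod_{i<j}K_{ij}^{-1},\qquad Z_0=1.
\]
For odd $N$ use the same formula after bordering the matrix skew-symmetrically by a last column with entries $1$. For odd $N$ define also $Y_N$ by using the last column $(z_1,\dots,z_N)$ instead.

These Pfaffians are antisymmetric in $z$ and have at most simple poles at $z_i-z_j=\pm1$. Hence $Z_N$ and $Y_N$ are symmetric polynomials. Counting factors gives
\begin{gather*}
\deg Z_N\le\delta_N,\qquad \deg Y_N\le\delta_N+1,\qquad \delta_N=\tbinom N2-\lfloor N/2\rfloor,\\
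Z_N(-z)=Z_N(z),\qquad Y_N(-z)=-Y_N(z).
\end{gather*}
Only the terms containing $K_{N-1,N}$ survive at its pole. Thus
\begin{equation}\label{rec}
Z_N(z_1,\dots,z_{N-2},y-1,y)=(-1)^NZ_{N-2}(z_1,\dots,z_{N-2})\prod_{j\le N-2}d(y-z_j),
\end{equation}
and the same relation holds for $Y_N$. Since $K(z_i-y)\sim1/y$ as $y\to\infty$, for odd $N$ we have
\begin{equation}\label{lead}
Z_{N+1}(z,y)=y^{N-1}Z_N(z)+O(y^{N-2}).
\end{equation}

To let $z\to0$, take divided differences of the rows and columns. This extracts the factor $\prod_{i<j}(z_j-z_i)$ and replaces $(K_{ij})$ by the matrix of Taylor coefficients of $K(x-y)$. Its entries, indexed by $0\le i,j<N$, are $(-1)^j(i+j)!/(i!\,j!)$ for odd $i+j$ and $0$ otherwise. The column of ones becomes $(1,0,\dots,0)$. Separating even and odd indices, we find
\begin{equation}\label{hankel}
Z_{2m}(0)=\frac{H_m}{\prod_{k<2m}k!},\qquad Z_{2m+1}(0)=\pm\frac{H'_m}{\prod_{k\le2m}k!},
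\end{equation}
where
\[
H_m=\det\big((2i+2j+1)!\big)_{0\le i,j<m},\qquad H'_m=\det\big((2i+2j+3)!\big)_{0\le i,j<m}.
\]
These are Gram determinants for the weight $te^{-t}$ on $(0,\infty)$, so they are positive. In particular, $Z_2(0)=1$, $Z_3(0)=\pm3$ and $Z_4(0)=7$.

\subsection{Polynomiality}\label{ss:poly}

We quote the following theorem of Di Francesco and Zinn-Justin \cite{DZ} and Knutson and Zinn-Justin \cite{KZ}.

\smallskip
\emph{For even $L$ there is a linear combination $\Psi_L(z)$ of link patterns such that $T(w|z)\Psi_L(z)=\Psi_L(z)$ for all $w$, whose coefficients are polynomials of total degree at most $\delta_L=L(L-2)/2$ and have the sum $Z_L(z)$.}
\smallskip

The same statement follows for odd $L$, with $\delta_L=(L-1)^2/2$. Indeed, let $y^k\Psi_L(z)$ be the leading term in $y$ of $\Psi_{L+1}(z,y)$, and regard the site $L+1$ as the point $-\infty$. Since $R(\infty)=1$, the nonzero vector $\Psi_L$ is fixed by $T(w|z)$. It is thus a multiple of $\psi$ and has nonzero coefficient sum. By \eqref{lead}, this forces $k=L-1$ and makes the sum equal to $Z_L$. The degree is at most $\delta_{L+1}-(L-1)=\delta_L$.

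So for all $L$ we have $\psi(z)=\Psi_L(z)/Z_L(z)$, and by \eqref{refl} the vector $\psi^*(z)$ is the reflection of $\Psi_L(-z)/Z_L(z)$.

The coefficients of $\check R$ have sum $1$. Hence \eqref{exch} and the uniqueness of the stationary states give
\begin{equation}\label{psiexch}
\psi(s_iz)=\check R_{i,i+1}(z_i-z_{i+1})\psi(z),\qquad
\psi^*(s_iz)\check R_{i,i+1}(z_i-z_{i+1})=\psi^*(z).
\end{equation}
By \eqref{rec}, $Z_L$ does not vanish identically on $z_L-z_{L-1}=\pm1$, so the states can be restricted to these hyperplanes. Since $\check R(1)=E$, the first relation in \eqref{psiexch} shows that $\psi(z',y-1,y)$ lies in the image of $C$. Now \eqref{cup} and uniqueness in size $L-2$ give
\begin{equation}\label{psirec}
\psi(z',y-1,y)=C\psi(z'),\qquad \psi^*(z',y-1,y)\,C=\psi^*(z').
\end{equation}

\subsection{Density of the infinite trajectory}

Let $L$ be odd. The density operator
\[
D(w|z)=\psi^*(z)M_0(w|z)\psi(z)
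\]
is a combination of the three pairings of four points, namely $\pm\infty$ and the two ends of the cut seam edge. Let $\rho_L(w|z)$ be the total coefficient of the two pairings that do not join $-\infty$ to $+\infty$. For physical parameters it is the probability that the seam edge of a given row lies on $\Gamma$.

Let $\sigma(z)$ be the total weight of the terms of $\psi^*\psi$ in which site $1$ lies on the strand from $-\infty$ to $+\infty$. Then $\sigma_L=\sigma(0)$. For $L=3$ and $z=0$ the three link patterns are equally likely by rotation invariance. Site $1$ is missed only if the same site, $2$ or $3$, is joined to infinity in both patterns. Hence
\begin{equation}\label{three}
\sigma_3=7/9.
\end{equation}

\subsection{Winding numbers}

Let $L$ be even. Orient the loop through the seam edge of a given row so that it crosses this edge eastwards, and let $S_L(w|z)$ be its mean winding number. The winding number $W$ of a loop is the signed number of its seam edges. If we sum the oriented winding number over all seam edges of one loop, we obtain $W^2$. By translation invariance, $S_L(u|0)$ is therefore the quantity $S_L$ of the introduction. All these sums converge absolutely in mean because of the barriers.

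The given edge contributes $1$ to the winding number. The seam edges $k+1$ rows above and $k+1$ rows below each contribute $\psi^*T^\bullet T^kT^\bullet\psi$. Thus
\begin{equation}\label{S}
S_L(w|z)=1+2\,\psi^*T^\bullet(w)\phi,\qquad \phi=\sum_{k\ge0}T(w)^kT^\bullet(w)\psi.
\end{equation}
Here $\phi$ is a combination of link patterns with one mark. A barrier annihilates such patterns, so $T^k\to0$ on them, and $\phi$ is the unique solution of
\begin{equation}\label{poisson}
\phi-T(w)\phi=T^\bullet(w)\psi.
\end{equation}

To solve this equation we add a row, labelled $1'$, with a large parameter $y$. With $J=P-E$ we have $J^2=1-E$ and
\[
R(y)=1+2y^{-1}J+2y^{-2}J^2+O(y^{-3}).
\]
An arc joining $i$ and $j$ is annihilated by $J_{1'i}+J_{1'j}$. Hence $M_{1'}(y)\psi=\psi+\varepsilon$ with $\varepsilon=O(y^{-2})$. Writing $R=R_{1'0}(y-w)$, we obtain from \eqref{ybe}
\begin{equation}\label{rtt}
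M_{1'}(y)T(w)=\tr_0\big(R^{-1}M_0(w)M_{1'}(y)R\big).
\end{equation}
Let $J=J_{1'0}$, and let $X_0$ be a diagram not involving the line $1'$. Then $\tr_0[J,X_0]=0$ and
\[
\tr_0(J^2X_0)=\tr_0(X_0J^2)=\tr_0X_0-X_{1'}^t,\qquad \tr_0(JX_0J)=\tr_0X_0-X_{1'}.
\]
Consequently, $\tr_0(R^{-1}X_0R)=\tr_0X_0+4y^{-2}(X_{1'}-X_{1'}^t)+O(y^{-3})$. Apply \eqref{rtt} to $\psi$. Since $R$ does not act on the sites, the result is
\[
\varepsilon-T(w)\varepsilon=4y^{-2}\big(M_{1'}(w)-M_{1'}(w)^t\big)\psi+O(y^{-3}).
\]
The operation $\tr^\bullet_{1'}$ sends $\varepsilon$ to $T^\bullet(y)\psi$ and $M_{1'}-M_{1'}^t$ to $2T^\bullet$. Comparing with \eqref{poisson}, we conclude that
\begin{equation}\label{phi}
\phi=\tfrac18\lim_{y\to\infty}y^2\,T^\bullet(y|z)\psi(z).
\end{equation}
In particular, $\phi$ does not depend on $w$. The coefficient of $y^{-2}$ in $T^\bullet(y|z)$ has degree at most $1$ in $z$. So $Z_L\phi$ is polynomial of degree at most $\delta_L+1$.

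\subsection{Common properties}

Let $f_L$ stand for $\rho_L$ if $L$ is odd and for $S_L$ if $L$ is even, with $S_0=1$. Put
\[
\Delta_L(w|z)=Z_L(z)^2\prod_{i=1}^Ld(w-z_i).
\]
By \eqref{phi}, \eqref{exch} and \eqref{cup}, the vector $\phi$ obeys the same relations \eqref{psiexch} and \eqref{psirec} as $\psi$. We insert these relations into the definition of $D$ and into \eqref{S}, and use that $d(u)R(u)$ is quadratic in $u$. This gives three properties.
\begin{itemize}
\item[(i)] $\Delta_Lf_L$ is a polynomial in $(w,z)$ of total degree at most $L^2+1$.
\item[(ii)] $f_L$ is symmetric in $z$.
\item[(iii)] $f_L(w|z',y-1,y)=f_{L-2}(w|z')$.
\end{itemize}
The bound in (i) is $2\delta_L+2L$ for odd $L$ and $2\delta_L+1+2L$ for even $L$. These properties alone leave an undetermined multiple of $\prod_{i<j}(1-(z_i-z_j)^2)$ in the numerator.

\section{Reduced qKZ equation}\label{s:qkz}

Following \cite{KNR}, we now give the cut row the spectral parameter of the first column, and then do the same for the reversed row. By crossing, these are the values $w=z_1$ and $w=z_1+1$.

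\subsection{First equation}

Let $L$ be odd. At $w=z_1$ the first vertex of the row is $P$. In every term the seam edge then continues into the vertical edge above this vertex, and one lies on $\Gamma$ exactly when the other does. The row can be absorbed into the lower state by $T\psi=\psi$.

At $w=z_1+1$ the first vertex is $E$. The seam edge continues into the vertical edge below, and the row is absorbed by $\psi^*T=\psi^*$. We obtain
\begin{equation}\label{first}
\rho_L(z_1+1|z)=\rho_L(z_1|z)=\sigma(z).
\end{equation}

\subsection{Second equation}

Let $L\ge2$ be even, and let $V$ put an upward mark on column $1$. The same observation gives
\[
T^\bullet(z_1)=VT(z_1),\qquad T^\bullet(z_1+1)=-T(z_1+1)V.
\]
By \eqref{poisson}, $T(z_1)\phi=\phi-V\psi$. Since $\psi^*VV\psi=1$, equation \eqref{S} yields
\[
S_L(z_1|z)=2\psi^*V\phi-1,\qquad S_L(z_1+1|z)=1-2\psi^*V\phi.
\]
Therefore,
\begin{equation}\label{second}
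S_L(z_1+1|z)=-S_L(z_1|z).
\end{equation}

\subsection{Uniqueness}\label{ss:uniq}

Let $L\ge2$. Suppose that $f$ has properties (i) and (ii), vanishes for $z_L=z_{L-1}+1$, and satisfies $f(z_1+1|z)=\pm f(z_1|z)$. By symmetry,
\[
\Delta_Lf=G(w|z)\prod_{i<j}\big(1-(z_i-z_j)^2\big),
\]
where $G$ is a polynomial, symmetric in $z$, with $\deg G\le L+1$. As $d(0)=d(1)$, the reduced qKZ equation becomes
\[
G(z_1|z)\prod_{j>1}d(z_1-z_j+1)=\pm\,G(z_1+1|z)\prod_{j>1}d(z_1-z_j).
\]
The polynomials $d(x)=(1+x)(2-x)$ and $d(x+1)=(2+x)(1-x)$ are coprime. Hence $G(z_1|z)$ is divisible by $\prod_{j>1}d(z_1-z_j)$, which has degree $2L-2$.

For $L\ge4$ this forces $G(z_1|z)=0$. Suppose that $L=3$, or that $L=2$ and $\deg(\Delta_2f)\le4$. Then $G(z_1|z)$ is a constant multiple of the product, and it vanishes provided that $f(0|0)=0$.

Once $G(z_1|z)=0$, the polynomial $G$ has the $2L$ roots $w=z_i$ and $w=z_i+1$. Since $2L>L+1$, it is zero. Thus \emph{$f=0$ for $L\ge4$, and also for $L=2,3$ under the additional conditions just stated.}

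\subsection{Solution}

Define, for odd and even $L$ respectively,
\begin{align*}
\tilde\rho_L(w|z)&=\frac{2\,Z_{L+1}(z,w)Z_{L+1}(z,w-1)}{\Delta_L(w|z)},\\
\tilde S_L(w|z)&=\frac{Y_{L+1}(z,w)Z_{L+1}(z,w-1)-Z_{L+1}(z,w)Y_{L+1}(z,w-1)}{\Delta_L(w|z)}.
\end{align*}
Properties (i) and (ii) follow from section \ref{ss:pf}. Property (iii) follows from \eqref{rec} and the identity $d(y-w)d(y-w+1)=d(w-y+1)d(w-y)$.

Put $\hat z=(z_2,\dots,z_L)$. Applying \eqref{rec} to the pair $(z_1-1,z_1)$ or $(z_1,z_1+1)$, we find
\begin{align*}
\tilde\rho_L(z_1+1|z)=\tilde\rho_L(z_1|z)&=\frac{Z_{L-1}(\hat z)Z_{L+1}(z,z_1)}{Z_L(z)^2},\\
\tilde S_L(z_1+1|z)=-\tilde S_L(z_1|z)&=\frac{Y_{L-1}(\hat z)Z_{L+1}(z,z_1)-Z_{L-1}(\hat z)Y_{L+1}(z,z_1)}{2Z_L(z)^2}.
\end{align*}
So the reduced qKZ equations hold as well. We can now apply section \ref{ss:uniq} inductively to $f=\rho_L-\tilde\rho_L$ and $f=S_L-\tilde S_L$. It remains to check the small sizes.

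For $L=0$ we have $\tilde S_0=w-(w-1)=1$. For $L=1$ the seam edge lies on $\Gamma$ exactly when the vertex carries a mirror, so $\rho_1=2/d(w-z_1)=\tilde\rho_1$.

For $L=2$ the functions $S_2$, $\tilde S_2$ and $\Delta_2$ are invariant under \eqref{refl}. Hence $\Delta_2f$ cannot have odd degree, and its degree is at most $4$. The same invariance gives $f(1|0)=f(0|0)$, while the reduced qKZ equation gives $f(1|0)=-f(0|0)$. Thus $f(0|0)=0$.

For $L=3$ we have $\tilde\rho_3(0|0)=7/9$ by \eqref{hankel}, and $\rho_3(0|0)=7/9$ by \eqref{three} and \eqref{first}.

We have proved that \emph{for all $L$ of the appropriate parity}
\begin{equation}\label{exact}
\rho_L=\tilde\rho_L,\qquad S_L=\tilde S_L,\qquad \sigma_L=\frac{Z_{L-1}(0)Z_{L+1}(0)}{Z_L(0)^2}.
\end{equation}
For example, $\sigma_5=7\cdot307/55^2$.

\section{Homogeneous limit}\label{s:hom}

\subsection{Orthogonal polynomials}

Put $(f,g)=\int_0^\infty fg\,te^{-t}dt$ and $\|f\|^2=(f,f)$. Let $p_n$ be the polynomial of degree $n$ that has the parity of $n$, has the leading coefficient $(2/\pi)^n/n!$, and is orthogonal to all polynomials of the same parity and lower degree. We prove in the appendix that, as $n\to\infty$,
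\begin{gather}
\|p_n\|^2\sim\frac{\pi^2n}8,\qquad p_n(0)^2\sim\frac{\log n}4\qquad(n\text{ even}),\label{even}\\
\int_0^\infty p_n(t)(\cosh xt-1)e^{-t}dt\sim\frac\pi4\tan^{n+1}\frac{\pi x}2\qquad(n\text{ odd}).\label{odd}
\end{gather}
The last relation is uniform in $0<x\le x_0$ for every $x_0<1$.

\subsection{Escape probability}

For $n=2m$ the determinant formula for orthogonal polynomials in the variable $t^2$ gives $p_n(0)^2/\|p_n\|^2=(H'_m)^2/(H_mH_{m+1})$. Together with \eqref{hankel}, \eqref{exact} and \eqref{even}, this yields
\begin{equation}\label{res1}
\sigma_L=\frac{\|p_{L-1}\|^2}{L\,p_{L-1}(0)^2}\sim\frac{\pi^2}{2\log L}.
\end{equation}

Use the same mirrors in $[-n,n]^2$ for the plane and for the cylinder of circumference $2n+1$. The motion of light is reversible. So a ray that stays in the square in the plane runs along a closed loop through its initial edge. This loop is also present on the cylinder, and the initial edge is not on $\Gamma$. Hence
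\begin{equation}\label{res2}
\theta_n\ge\sigma_{2n+1}=\frac{\pi^2+o(1)}{2\log n}.
\end{equation}

\subsection{Stiffness}

Let $L$ be even and $n=L-1$. Put
\[
\eta(x)=\frac{Y_{L+1}(0,x)}{Z_L(0)}K(x)^L,\qquad \zeta(x)=\frac{Z_{L+1}(0,x)}{Z_L(0)}K(x)^L.
\]
Take the limit $z\to0$ as in section \ref{ss:pf} and expand the Pfaffians along the row of $x$. This shows that $\eta(x)-x$ and $\zeta(x)-1$ are linear combinations of $K,K',\dots,K^{(L-1)}$. Both $\eta$ and $\zeta$ are $O(x^L)$ at $0$. These conditions determine them, since $\det(K^{(i+j)}(0))_{0\le i,j<L}=\pm H_{L/2}^2\ne0$.

Consider the polynomial
\begin{equation}\label{kernel}
k(t)=\sum_{j<n,\ j\text{ even}}\frac{p_j(0)p_j(t)}{\|p_j\|^2}.
\end{equation}
It satisfies $(k,f)=f(0)$ for all even polynomials $f$ of degree less than $n$. As $K(x)=\int_0^\infty\sinh(xt)e^{-t}dt$ for $|x|<1$, the function
\[
x-\int_0^\infty k(t)\sinh(xt)e^{-t}dt
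\]
differs from $x$ by a combination of $K,K'',\dots,K^{(L-2)}$, and it is $O(x^{L+1})$. So it equals $\eta$, and its derivative equals $\zeta$. Since $\eta$ is odd and $K(u)K(u-1)=-1/d(u)$, equation \eqref{exact} becomes
\begin{equation}\label{wronsk}
S_L=\eta(u)\eta'(1-u)+\eta'(u)\eta(1-u).
\end{equation}
For example, $S_2=11/27$ at $u=1/2$.

The polynomial $tk(t)$ is orthogonal to the odd polynomials of lower degree. Comparing leading coefficients and using \eqref{even}, we get
\begin{equation}\label{lambda}
tk(t)=\lambda_np_n(t),\qquad \lambda_n=\frac{\pi n\,p_{n-1}(0)}{2\|p_{n-1}\|^2},\qquad \lambda_n^2\sim\frac{4\log n}{\pi^2}.
\end{equation}
Because $(k,1)=1$, the derivative $\eta'(x)$ is $-\lambda_n$ times the integral in \eqref{odd}. We integrate it from $0$ to $u$. The logarithmic derivative of $\tan(\pi x/2)$ is $\pi/\sin\pi x$, so Laplace's method gives
\[
\eta'(u)\sim-\frac{\pi\lambda_n}4\tan^L\frac{\pi u}2,\qquad \eta(u)\sim\frac{\sin\pi u}{\pi L}\,\eta'(u).
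\]
The same holds at $1-u$, and the two tangents are reciprocal. Thus \eqref{wronsk} yields
\begin{equation}\label{res3}
LS_L\sim\frac{\pi\lambda_n^2}8\sin\pi u\sim\frac{\sin\pi u}{2\pi}\log L.
\end{equation}
Relations \eqref{res1}, \eqref{res2} and \eqref{res3} are the results announced in \eqref{main}.

\section{Conclusions}

For the integrable mirror model, the discrete reduced qKZ equations and the polynomiality of the stationary state determine two observables at every finite width. Both obey logarithmic laws, and at mirror density $8/9$ the stiffness has the coefficient $1/2\pi$ predicted in \cite{NSSO}. In the plane it follows that $\theta_n=n^{-o(1)}$. So these models do not have the escape exponent of percolation hulls.

Two questions remain open. The two-sided asymptotics are proved on cylinders, and our comparison with the plane goes in one direction only. Thus we have not shown that $\theta_n=O(1/\log n)$, or even that $\theta_n\to0$. Also, the method needs the weights \eqref{weights}, whereas the same laws are expected at every mirror density strictly between $0$ and $1$.

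\appendix
\section{Asymptotics of the orthogonal polynomials}

Integrals without limits are taken over $(0,\infty)$ with respect to $t$.

\subsection{Reference polynomials}

Put $v(t)=t/(2\sinh t)$, so that $te^{-t}=(1-e^{-2t})v$. We compare $p_n$ with the Meixner--Pollaczek polynomials $m_n$ defined by
\begin{equation}\label{gen}
\sum_{n\ge0}m_n(t)r^n=\frac1{1+r^2}\exp\Big(\frac{2t}\pi\arctan r\Big).
\end{equation}
They have the same parity and leading coefficient as $p_n$. Differentiation in $r$ and in $t$ gives
\begin{equation}\label{mrec}
m_n+m_{n-2}=\frac{2t}{\pi n}\,m_{n-1},\qquad m_n'=\frac2\pi\sum_{0\le j<n/2}\frac{(-1)^j}{2j+1}\,m_{n-1-2j}.
\end{equation}

For $|\operatorname{Re}x|<1$ one has the classical integral $\int_{\mathbb R}e^{xt}v=\pi^2/(4\cos^2(\pi x/2))$. Combined with \eqref{gen}, it gives
\begin{equation}\label{laplace}
\int_{\mathbb R}m_ne^{xt}v=\frac{\pi^2(n+1)}4\,\frac{\tan^n(\pi x/2)}{\cos^2(\pi x/2)}.
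\end{equation}
Expanding at $x=0$, we see that the $m_n$ are orthogonal on $\mathbb R$ for the weight $v$, with $\int_{\mathbb R}m_n^2v=\pi^2(n+1)/4$. Fourier inversion of \eqref{laplace} gives
\begin{equation}\label{fourier}
m_n(t)v(t)=\frac{n+1}4\int_{-1}^1(iy)^n\exp\Big(-\frac{2it}\pi\artanh y\Big)dy.
\end{equation}
Hence $|m_n|v\le1/2$, and $|m_n(t)|\le e^t$ for $t\ge0$.

Put $X_n=(\int p_n^2e^{-t})^{1/2}$ and $q_n=p_n-m_n$. The polynomial $q_n$ has degree less than $n$ and the parity of $n$. So $(q_n,p_n)=0$ and $\int q_nm_nv=0$. Using the Cauchy--Schwarz inequality in the last step, we get
\begin{equation}\label{energy}
\|q_n\|^2=-(q_n,m_n)=\int q_nm_ne^{-2t}v\le\frac12\int(|p_n|+|m_n|)e^{-2t}\le X_n+1.
\end{equation}
Since $\int m_n^2e^{-2t}v\le1/2$, it follows that
\begin{equation}\label{norm}
\|p_n\|^2=\|m_n\|^2-\|q_n\|^2=\frac{\pi^2n}8+O(X_n+1).
\end{equation}

\subsection{Even degree}

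Let $n$ be even. We first use the argument of Szeg\H{o} \cite[Theorem 7.2]{Sz}. The zeros of $p_n$ are $\pm t_j$ with $t_j>0$, and
\[
p_np_n'e^{-t}=2\sum_j\frac{p_n^2}{t^2-t_j^2}\,te^{-t}.
\]
Each summand has integral zero by orthogonality, and it changes sign once, from minus to plus. So $\int_0^sp_np_n'e^{-t}\le0$, with equality at $s=\infty$. Integrating $(p_n^2e^{-t})'$, we obtain $p_n(s)^2e^{-s}\le p_n(0)^2$ and $p_n(0)^2=X_n^2$. Thus, for $0<\delta<1$,
\begin{equation}\label{cut}
(1-\delta)X_n^2\le\int_\delta^\infty p_n^2e^{-t}\le X_n^2=p_n(0)^2.
\end{equation}

Next we evaluate the corresponding integral for $m_n$. By \eqref{mrec}, $m_n(0)=\pm1$ and
\[
h_n:=\frac{m_n-m_n(0)}t=\frac2\pi\sum_{0\le j<n/2}\frac{(-1)^j}{n-2j}\,m_{n-1-2j}.
\]
The function $\chi=-v'/t$ is even, positive and continuous, and $\chi\sim e^{-t}$ as $t\to\infty$. We integrate by parts and use $\int_{\mathbb R}m_nh_n'v=0$ together with \eqref{mrec}. This gives
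\[
\int_{\mathbb R}m_n\big(m_n-m_n(0)\big)\chi=\int_{\mathbb R}m_n'h_nv=\sum_{0\le j<n/2}\frac1{2j+1}=\frac{\log n}2+O(1).
\]
The term containing $m_n(0)$ is $O\big((\int m_n^2\chi)^{1/2}\big)$. Hence $\int m_n^2\chi\sim(\log n)/4$. The $m_n$ are uniformly bounded on compact sets, so for every fixed $\delta$
\[
\int_\delta^\infty m_n^2e^{-t}\sim\frac{\log n}4.
\]

By \eqref{energy}, $\int_\delta^\infty q_n^2e^{-t}\le(X_n+1)/\delta$. The triangle inequality therefore gives
\[
\Big|\Big(\int_\delta^\infty p_n^2e^{-t}\Big)^{1/2}-\Big(\int_\delta^\infty m_n^2e^{-t}\Big)^{1/2}\Big|\le\Big(\frac{X_n+1}\delta\Big)^{1/2}.
\]
With \eqref{cut}, this shows first that $X_n\to\infty$, and then that all limit points of $(\log n)/(4X_n^2)$ lie in $[1-\delta,1]$. As $\delta$ is arbitrary, $X_n^2\sim(\log n)/4$. Together with \eqref{norm}, this proves \eqref{even}.

\subsection{Odd degree}

Let $n$ be odd. Relations \eqref{kernel} and \eqref{lambda} rely only on the even case. Integration by parts gives
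\[
\lambda_n^2X_n^2=\int t^2k^2e^{-t}=2(k,k)+2(k,tk')=2k(0).
\]
By \eqref{even}, $k(0)=O(\log^2n)$. Hence $X_n^2=O(\log n)$, and \eqref{norm} gives $\|p_n\|^2\sim\pi^2n/8$.

For $0<x<1$ put $r=\tan(\pi x/2)$ and define the odd function $g_n$ by
\[
\frac{\cosh xt-1}t=\frac2\pi\sum_{j\le n,\ j\text{ odd}}\frac{r^{j+1}}{j+1}\,m_j(t)+g_n(t).
\]
Integrating \eqref{laplace} in $x$, we see that $\int g_nm_jv=0$ for odd $j\le n$. So $\int g_np_nv=0$.

For $r<1$, integration of \eqref{gen} in $r$ shows that $g_n$ is the sum of the remaining terms with odd $j>n$. By \eqref{fourier},
\[
g_n(t)v(t)=\frac1{2\pi}\int_{-1}^1\frac{r\,(iry)^{n+2}}{1+r^2y^2}\exp\Big(-\frac{2it}\pi\artanh y\Big)dy.
\]
Both sides are real analytic in $r$, so this identity holds for all $r>0$. Thus $|g_n|v\le r^{n+3}/(\pi(n+3))$, and
\[
|(p_n,g_n)|=\Big|\int p_ng_ne^{-2t}v\Big|\le\frac{r^{n+3}X_n}{\pi(n+3)}.
\]
The integral in \eqref{odd} is therefore
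\[
\frac{2\,r^{n+1}}{\pi(n+1)}\|p_n\|^2+(p_n,g_n)=\frac\pi4\,r^{n+1}\big(1+o(1)\big),
\]
uniformly for bounded $r$. This proves \eqref{odd}.

\end{document}
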